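\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\def\R{{\mathbb R}} \def\E{{\mathbb E}} \def\P{{\mathbb P}} \def\1{{\bf 1}}
\def\sC{{\mathcal C}} \def\sT{{\mathcal T}} \def\sF{{\mathcal F}} \def\sH{{\mathcal H}}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\TV}{TV}

\title{\Large\bf Minimal thinness and harmonic measure for L\'evy processes in arbitrary open sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a volume test for minimal thinness that holds for every L\'evy process and every open set $D\subset\R^d$, at almost every boundary point with respect to harmonic measure: what is left of $D$ after removing a minimally thin set has upper density at least $1/2$. It follows that the Martin boundary is almost everywhere at most two-to-one over the Euclidean boundary. For Brownian motion the method also shows that, in every dimension $d$, harmonic measure is carried by a set of Hausdorff dimension at most $d-1/20$.
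\end{abstract}

\section{Introduction}

A subset $E$ of an open set $D\subset\R^d$ is minimally thin at a boundary point if the process conditioned to leave $D$ at that point eventually stays out of $E$. The notion goes back to Lelong-Ferrand and Na\"{\i}m, and this description of it to Doob; see \cite{Doo}. Beurling \cite{Beu} and Dahlberg \cite{Dah} found that in a smooth domain minimal thinness can be tested by volume: a set that is minimally thin at $z$ satisfies $\int_{E\cap B(z,1)}|x-z|^{-d}dx<\infty$. Kim, Song and Vondra\v{c}ek \cite{KSV1,KSV2} obtained volume tests and Wiener-type tests for a class of purely discontinuous symmetric L\'evy processes, first in the half-space and then in $\kappa$-fat open sets.

These results depend on the boundary Harnack principle, as does the identification of the Martin boundary on which they are based. For jump processes with a sufficiently regular L\'evy density the principle holds in all open sets, and the boundary theory has been developed in that generality in \cite{BKK,JK,KSV3}. For a general L\'evy process it fails, and in a general open set it fails for Brownian motion too. A single boundary point may then carry infinitely many minimal Martin points, and the natural question is what happens at \emph{almost every} point with respect to harmonic measure.

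For Brownian motion two answers are well known. Tsirelson \cite{Tsi} proved Bishop's conjecture \cite{Bis} that the harmonic measures of three disjoint domains have no common part. His proof rests on the theory of Brownian filtrations, and Tolsa and Volberg \cite{TV} later gave a proof by blow-up analysis. Bourgain \cite{Bou} proved that harmonic measure is always carried by a set of dimension at most $d-b_d$, where $b_d>0$ depends only on $d$. We write $b_d$ for the best such constant. Then $b_2=1$ by Jones and Wolff \cite{JW}, and $b_d<1$ for $d\ge3$ by Wolff \cite{Wol}. Bishop \cite{Bis} conjectured that $b_d=1/(d-1)$. The best lower bounds that we know of are those of Badger and Genschaw \cite{BG}:
$$
b_3\ge 10^{-15},\qquad b_4\ge2\cdot10^{-26},\qquad b_d\ge c\,d^{-2d(d-1)}/\log d .
$$

In this paper we prove a volume test for minimal thinness that needs no assumption on the L\'evy process or on the open set. It extends Tsirelson's theorem to all L\'evy processes. The idea behind the test also yields $b_d\ge 1/20$ for every $d$.

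We now fix the setting. Let $X=(X_t,\P_x)$ be an arbitrary L\'evy process in $\R^d$, realized on the space of c\`adl\`ag paths with the usual filtration $(\sF_t)$ and shifts $(\theta_t)$. For a probability density $g$ on $\R^d$ put $\P_g=\int\P_x\,g(x)dx$. Let $D\subset\R^d$ be open, let $\tau=\inf\{t\ge0:X_t\notin D\}$, and let $X^D$ be $X$ killed at time $\tau$. The event of a continuous exit and the \emph{boundary harmonic measure} are
$$
\sC=\{0<\tau<\infty,\ X_{\tau-}=X_\tau\},\qquad \omega^x=\P_x(\sC,\ X_\tau\in\cdot\,),
$$
and $\omega^g$ is defined likewise. These measures live on $\partial D$. For Brownian motion $\omega^x$ is the classical harmonic measure. For an isotropic stable process it is nonzero when, for instance, $D^c$ is nonpolar and has zero volume.

\begin{defn}
(1) For a Borel set $E\subset D$, let $\sT_E$ be the event that $\sC$ occurs and that there is $q<\tau$ with $X_t\notin E$ for all $t\in[q,\tau)$.

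\noindent
(2) An event $A\in\sF_\tau$ with $A\subset\sC$ is \emph{final} if $\1_A\circ\theta_t=\1_A$ on $\{t<\tau\}$ for every $t\ge0$.
\end{defn}

Suppose that $X^D$ has a Martin boundary in the sense of \cite{KW}, as it does for Brownian motion in a Greenian domain and for the processes of \cite{KSV2}. On $\sC$ the path then converges in the Martin topology to a minimal point $\xi$, and the events determined by $\xi$ are final. Up to a null set, $\sT_E$ is the event that $E$ is minimally thin at $\xi$; see \cite{Doo,Fol}. We work with $\sT_E$ and with final events because they make sense even when no Martin boundary is available.

Write $\den_r(U,z)=|U\cap B(z,r)|/|B(z,r)|$. Our first main result is the volume test.

\begin{thm}\label{t:half}
Let $X$ be any L\'evy process, $D$ any open set, $E\subset D$ a Borel set and $g$ a probability density.

\noindent
(1) If $\varphi\ge0$ is $\P_g$-integrable and vanishes off $\sT_E$, then
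$$
\liminf_{r\to0}\ \E_g\big[\varphi\,\den_r(D\setminus E,X_\tau)\big]\ \ge\ \tfrac12\,\E_g[\varphi].
$$
(2) $\P_g$-almost surely on $\sT_E$, we have $\limsup_{r\to0}\den_r(D\setminus E,X_\tau)\ge\frac12$.
\end{thm}

The case $E=\emptyset$ says that harmonic measure lives on the points where $D$ has upper density at least $1/2$. We have not seen this statement before, even for Brownian motion in $\R^3$. The half-space shows that $1/2$ cannot be improved.

The second main result describes the boundary.

\begin{thm}\label{t:two}
Let $X$, $D$ and $g$ be as in Theorem \ref{t:half}.

\noindent
(1) The measure $\omega^g$ is singular with respect to Lebesgue measure.

\noindent
(2) There is a final event $A$ such that every final event is $\P_g$-a.s.\ equal to
$$
\big(A\cap\{X_\tau\in H_1\}\big)\cup\big((\sC\setminus A)\cap\{X_\tau\in H_2\}\big)
$$
for some Borel sets $H_1,H_2\subset\partial D$.
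\end{thm}

When the Martin boundary exists, (2) says that $\xi$ is a function of $X_\tau$ and $\1_A$. Thus, once a null set of Martin points is discarded, at most two lie over each point of $\partial D$. Brownian motion in the complement of a disc in $\R^3$ shows that two can occur. The original form of Tsirelson's theorem extends as well, and the three processes may even be different.

\begin{corollary}\label{c:triple}
Let $D_1,D_2,D_3$ be disjoint open sets, and let $\omega_i$ be the boundary harmonic measure of $D_i$ for some L\'evy process $X^{(i)}$ and some initial density $g_i$. Then $\omega_1\wedge\omega_2\wedge\omega_3=0$.
\end{corollary}

For processes with an absolutely continuous resolvent, Theorem \ref{t:half}(2), Theorem \ref{t:two} and Corollary \ref{c:triple} also hold with fixed starting points in place of initial densities. This covers space-time Brownian motion, that is, caloric measure, for which the corollary was proved under a regularity assumption on the domains in \cite{MP}.

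For Brownian motion, Theorem \ref{t:two}(1) has a quantitative form that does not deteriorate as the dimension grows. This is the third main result.

\begin{thm}\label{t:dim}
Let $X$ be Brownian motion in $\R^d$, $d\ge2$, let $D$ be any open set and let $x\in D$. Then $\omega^x$ is carried by a set of zero $(d-\frac1{20})$-dimensional Hausdorff measure. In particular, $b_d\ge\frac1{20}$ for every $d$.
\end{thm}

So $b_d$ stays between two absolute constants. The inequality $b_d\ge1/(d-1)$ predicted by Bishop holds for $d\ge21$, and the predicted equality fails for $d\ge22$. We have not tried to optimize the number $1/20$. Example \ref{ex:stable} shows that there is no dimension drop for isotropic stable processes.

Theorems \ref{t:half} and \ref{t:two} give no information at a prescribed boundary point, and they are empty when $X$ always leaves $D$ by a jump. They therefore do not contain the pointwise criteria of \cite{KSV2}.

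All the proofs start from one observation. Of two nearby translates of a path, one leaves $D$ first, and at that moment the other is still in $D$. Comparing a path with a small perturbation of itself is also the starting point of \cite{Tsi}, where the perturbation is a correlated Brownian motion. Section \ref{s:trans} makes the observation precise, and Section \ref{s:thin} deduces the results for general L\'evy processes.

The remaining sections prove Theorem \ref{t:dim}. We play the thickness of the boundary against its accessibility, as Bourgain did, but we use the heat semigroup in place of cubes. Section \ref{s:rev} combines the observation above with time reversal to show that the Green potential is fairly large on about half of the smoothed harmonic measure. Section \ref{s:ent} shows that a measure of nearly full dimension changes little from scale to scale, and that the Green potential is small on most of its smoothed mass. Measuring dimension by entropy averaged over scales is a familiar device; see \cite{GS,HS}. Section \ref{s:dim} puts the estimates together.

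We end the introduction with some notation. We write $B(x,r)$ for an open ball, $|U|$ for Lebesgue measure and $\sH^s$ for Hausdorff measure. The symbol $\wedge$ denotes the minimum of numbers, functions or measures. Absolutely continuous measures are identified with their densities. For probability measures, $\TV(\alpha,\beta)=\sup_U|\alpha(U)-\beta(U)|$. Hitting times of Borel sets are universally measurable, and all measures are completed. The constants $c_1,c_2,\dots$ and the $O(\cdot)$ terms may depend on all the data, including $d$, but not on the scale.

\section{Exit times of translated paths}\label{s:trans}

Write a path as $X_t=x+w(t)$ with $w(0)=0$, and put $m(dx,dw)=dx\,\P_0(dw)$. Thus $\P_g=g(x)\,m$. For a function $f$ of the path and $y\in\R^d$, let $f^y(x,w)=f(x+y,w)$. In particular, $\tau^y$ is the exit time from $D$ of the translated path $X+y$. The measure $m$ is invariant under these translations. By continuity of translations in $L^1(\R^d)$ and dominated convergence in $w$,
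\begin{equation}\label{e:cont}
\lim_{y\to0}\int|f^y-f|\,dm=0,\qquad f\in L^1(m).
\end{equation}

\begin{lemma}\label{l:ties}
For Lebesgue almost every $y$ we have $m(\sC\cap\{\tau^y=\tau\})=0$.
\end{lemma}

\begin{proof}
Fix $w$ and a continuity point $t>0$ of $w$, and let $U=\{x:\tau(x,w)=t\}$. Then $U+w(t)\subset D^c$, while $U+w(s)\subset D$ for $s<t$. Hence $U$ is disjoint from its translates by the vectors $w(s)-w(t)$, which tend to $0$ as $s\uparrow t$. A set of positive measure meets all its sufficiently small translates, so $|U|=0$.

For $(x,w)\in\sC$ we may take $t=\tau(x,w)$, and we get $|\{y:\tau^y(x,w)=\tau(x,w)\}|=0$. Fubini's theorem finishes the proof.
\end{proof}

\begin{lemma}\label{l:order}
Let $k_r$, $r>0$, be even probability densities converging weakly to the point mass at $0$ as $r\to0$. For every nonnegative $f\in L^1(m)$,
$$
\liminf_{r\to0}\int k_r(y)\int_{\{\tau\le\tau^y\}}f\wedge f^y\,dm\,dy\ \ge\ \frac12\int f\,dm .
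$$
If $f$ vanishes off $\sC$, the same holds with $\{\tau<\tau^y\}$ in place of $\{\tau\le\tau^y\}$.
\end{lemma}

\begin{proof}
Denote the inner integral by $e(y)$. Translating by $y$ gives $e(-y)=\int_{\{\tau^y\le\tau\}}f^y\wedge f\,dm$. Therefore $e(y)+e(-y)\ge\int f\wedge f^y\,dm$, which tends to $\int f\,dm$ by \eqref{e:cont}. Since $k_r$ is even, the first claim follows. The second then follows from Lemma \ref{l:ties}.
\end{proof}

\section{Minimal thinness at almost every boundary point}\label{s:thin}

\begin{proof}[Proof of Theorem \ref{t:half}]
(1) By the definition of $\sT_E$ we can write $g\varphi=\sum_qf_q$. Here $q$ runs over the positive rationals, and $f_q\ge0$ vanishes unless $\sC$ occurs, $q<\tau$, and $X_t\in D\setminus E$ for all $t\in[q,\tau)$.

Suppose that $f_q\wedge f_q^y>0$ and $\tau<\tau^y$. Then $q<\tau<\tau^y$, and $X+y$ stays in $D\setminus E$ during $[q,\tau^y)$. Hence $X_\tau+y\in D\setminus E$. If $k_r$ is the uniform density on $B(0,r)$, we obtain
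\begin{align*}
\E_g\big[\varphi\,\den_r(D\setminus E,X_\tau)\big]
&=\sum_q\int k_r(y)\int f_q\,\1_{D\setminus E}(X_\tau+y)\,dm\,dy\\
&\ge\sum_q\int k_r(y)\int_{\{\tau<\tau^y\}}f_q\wedge f_q^y\,dm\,dy .
\end{align*}
Apply Fatou's lemma to the sum and Lemma \ref{l:order} to each term.

(2) Let $A$ be the part of $\sT_E$ on which the upper density is less than $1/2$. If $\P_g(A)>0$, the reverse Fatou lemma contradicts (1) with $\varphi=\1_A$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:triple}]
Let $\kappa=\omega_1\wedge\omega_2\wedge\omega_3$. Apply Theorem \ref{t:half}(1) to $X^{(i)}$ and $D_i$, with $E=\emptyset$ and $\varphi=\1_{\sC}\,\frac{d\kappa}{d\omega_i}(X^{(i)}_\tau)$. This gives
$$
\liminf_{r\to0}\int\den_r(D_i,z)\,\kappa(dz)\ge\tfrac12\kappa(\R^d),\qquad i=1,2,3 .
$$
Since $\sum_i\den_r(D_i,z)\le1$, we get $\frac32\kappa(\R^d)\le\kappa(\R^d)$, and so $\kappa=0$.
\end{proof}

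To repeat this argument inside one open set, we separate final events by subsets of $D$.

\begin{lemma}\label{l:final}
Let $A$ be a final event and $h_A(x)=\P_x(A)$. Then $h_A$ is excessive for $X^D$, and $h_A(X_t)\to\1_A$ as $t\uparrow\tau$, $\P_g$-a.s.\ on $\sC$.
\end{lemma}

\begin{proof}
By the Markov property, $\E_x[h_A(X_t);t<\tau]=\P_x(A,\,t<\tau)$, which increases to $h_A(x)$ as $t\downarrow0$. So $h_A$ is excessive. It is therefore nearly Borel and right continuous along almost every path on $[0,\tau)$; see \cite[II.2.12]{BlG}.

Let $M$ be the c\`adl\`ag martingale $M_t=\P_g(A\,|\,\sF_t)$. Then $M_t=h_A(X_t)$ for all $t<\tau$, and $M_\tau=\1_A$ on $\sC$. By the martingale representation theorem for L\'evy processes \cite[III.4.34]{JS}, $M$ can jump only when $X$ does. Hence $M_{\tau-}=M_\tau$ on $\sC$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:two}]
(1) By Theorem \ref{t:half}(2) with $E=\emptyset$, the measure $\omega^g$ is carried by the points of $D^c$ at which $D$ has upper density at least $1/2$. By Lebesgue's density theorem these points form a null set.

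(2) For a final event $A$, let $p_A$ be the density of $\P_g(A,\,X_\tau\in\cdot\,)$ with respect to $\omega^g$. We first show that for disjoint final events $A_1,A_2,A_3$,
\begin{equation}\label{e:three}
p:=p_{A_1}\wedge p_{A_2}\wedge p_{A_3}=0\qquad\omega^g\text{-a.e.}
\end{equation}
The sets $\{h_{A_i}>1/2\}\subset D$ are disjoint, because $\sum_ih_{A_i}\le1$. Being nearly Borel, each contains a Borel set $U_i$ such that the remainder is $\P_g$-a.s.\ never visited by $X^D$. By Lemma \ref{l:final}, $A_i\subset\sT_{D\setminus U_i}$ up to a null set. Theorem \ref{t:half}(1) with $\varphi=\1_{A_i}\,(p/p_{A_i})(X_\tau)$ gives
$$
\liminf_{r\to0}\int\den_r(U_i,z)\,p(z)\,\omega^g(dz)\ge\frac12\int p\,d\omega^g .
$$
Summing over $i$ proves \eqref{e:three}.

Put $S_A=\{0<p_A<1\}$. Given final events $A_1,A_2,\dots$, the final event
$$
A=\bigcup_n\Big(A_n\cap\Big\{X_\tau\in S_{A_n}\setminus\bigcup_{j<n}S_{A_j}\Big\}\Big)
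$$
satisfies $S_A=\bigcup_nS_{A_n}$ up to a null set. Hence some final event $A$ maximizes $\omega^g(S_A)$, and then $S_{A'}\subset S_A$ up to a null set for every final $A'$.

Let $A'$ be final. We claim that $p_{A\cap A'}\wedge p_{A\setminus A'}=0$ a.e. On $S_A$ this is \eqref{e:three}, with $\sC\setminus A$ as the third event. Off $S_A$ it holds because a point where both densities are positive lies in $S_{A\cap A'}$. Consequently $A\cap A'=A\cap\{X_\tau\in H_1\}$ a.s., where $H_1=\{p_{A\cap A'}>0\}$. The same argument with $\sC\setminus A$ in place of $A$ gives $H_2$.
\end{proof}

Suppose now that $X$ has an absolutely continuous resolvent, and take $g>0$. If a final event $A$ is $\P_g$-null, then the excessive function $h_A$ vanishes almost everywhere, and hence everywhere. Thus $\P_x\ll\P_g$ on final events, and in particular $\omega^x\ll\omega^g$. This proves the assertion about fixed starting points made in the introduction.

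\section{Brownian motion seen from its exit point}\label{s:rev}

In this section and the next, $X$ is Brownian motion with generator $\Delta$, and $P_t=e^{t\Delta}$ is convolution with the Gaussian density $\gamma_t$ of covariance $2tI$. We assume that $D$ is bounded and connected and that $g\in C_c^\infty(D)$. Put $\mu=\omega^g$. Let $u=G_Dg$ be the Green potential of $g$, extended by zero off $D$, so that
$$
\int fu\,dx=\E_g\int_0^\tau f(X_t)\,dt,\qquad f\ge0 .
$$
The following facts are classical \cite{Doo}. The function $u$ is bounded. In $D$ it is smooth and positive, with $\Delta u=-g$. It tends to $0$ at every regular boundary point, and $\mu$-almost every point is regular. Finally, Dynkin's formula gives
\begin{equation}\label{e:lap}
\Delta u=\mu-g\qquad\text{as distributions on }\R^d .
\end{equation}

Our estimates hold on average over scales. For a locally bounded function $F\ge0$ on $(0,\infty)$, put
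$$
\Av F(t)=\limsup_{\delta\to0}\frac1{\log(1/\delta)}\int_\delta^1F(t)\,\frac{dt}t .
$$
This functional is subadditive, is unchanged when $F(t)$ is replaced by $F(ct)$, and satisfies $\Av\sqrt F\le\sqrt{\Av F}$. If $F$ is bounded and depends on a random parameter, then $\Av\E F\le\E\Av F$ by the reverse Fatou lemma.

Let $Z_s=X_{(\tau-s)^+}$ be the reversed path and let $\eta_s$ be the law of $Z_s$ under $\P_g$. Define
$$
V(s)=\int_0^{s\wedge\tau}|\nabla\log u(Z_r)|\,dr .
$$

\begin{lemma}\label{l:drift}
$\P_g$-almost surely, $V$ is finite and $\Av\big(V(t)/\sqrt t\,\big)\le2$.
\end{lemma}

\begin{proof}
Put $Q(s)=\int_{s\wedge\tau}^\tau|\nabla\log u(Z_r)|^2dr$. By It\^o's formula, for $t<\tau$,
$$
\log u(X_t)=\log u(X_0)+M_t-\tfrac12\langle M\rangle_t-\int_0^t\frac gu(X_r)\,dr,
$$
where $M$ is a continuous local martingale on $[0,\tau)$ with $\frac12\langle M\rangle_t=Q(\tau-t)$. The function $g/u$ is bounded, and the left side tends to $-\infty$ as $t\uparrow\tau$. Hence $\langle M\rangle_t\to\infty$, since otherwise $M$ would converge. It follows that $M_t/\langle M\rangle_t\to0$, and so
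$$
Q(s)\sim\log\frac1{u(Z_s)}\qquad\text{as }s\to0 .
$$
On the other hand, $\E_g\int_0^\tau u(X_t)^{-1}dt=|D|<\infty$. Since $Q$ is non-increasing, for each $c<1$ and all small $s$ we have
$$
s\,e^{cQ(s)}\le\int_0^se^{cQ(r)}dr\le\int_0^s\frac{dr}{u(Z_r)}\le1 .
$$
Thus $Q(s)\le(1+o(1))\log(1/s)$ as $s\to0$.

The Cauchy--Schwarz inequality on dyadic intervals now gives
$$
V(\delta)\le\sum_{j\ge1}\big(2^{-j}\delta\,Q(2^{-j}\delta)\big)^{1/2}=O\big(\sqrt{\delta\log(1/\delta)}\,\big).
$$
Integrating by parts and using Cauchy--Schwarz once more, we get
$$
\int_\delta^1\frac{V(t)}{t^{3/2}}\,dt\le\frac{2V(\delta)}{\sqrt\delta}+2\int_\delta^1\frac{dV(t)}{\sqrt t}
\le\frac{2V(\delta)}{\sqrt\delta}+2\sqrt{Q(\delta)\log(1/\delta)} .
$$
The right side is at most $(2+o(1))\log(1/\delta)$.
\end{proof}

The next lemma says that, after Gaussian smoothing, a short piece of the reversed path is hard to tell from a free Brownian motion.

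\begin{lemma}\label{l:free}
For every $v>0$ we have $\Av\TV(P_t\eta_{vt},P_{(1+v)t}\mu)\le2\sqrt{v/\pi}$.
\end{lemma}

\begin{proof}
By Nagasawa's time reversal theorem \cite{Nag}, $(Z_s)_{0<s<\tau}$ is a homogeneous Markov process with transition density $p_D(s,x,y)u(y)/u(x)$, where $p_D$ is the transition density of $X^D$. This is the diffusion with generator $\Delta+2\nabla\log u\cdot\nabla$, killed at rate $g/u$. By Lemma \ref{l:drift} we may define the continuous process
$$
W_s=Z_s-Z_0-2\int_0^{s\wedge\tau}\nabla\log u(Z_r)\,dr .
$$
For each $s_0>0$, the process $(W_s-W_{s_0})_{s\ge s_0}$ is a martingale in the right continuous filtration of the reversed process, with bracket $2(s\wedge\tau-s_0\wedge\tau)I$. We can let $s_0\to0$ in $L^2$, so the same is true for $s_0=0$. Continue $W$ after time $\tau$ by an independent Brownian motion. By L\'evy's characterization, $W$ is then a Brownian motion independent of $Z_0$. Since $Z_0$ has law $\mu$, the law of $Z_0+W_s$ is $P_s\mu$.

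On $\{s<\tau\}$ we have $|Z_s-(Z_0+W_s)|\le2V(s)$. In every dimension, $\TV(\gamma_t,\gamma_t(\cdot-y))\le|y|/(2\sqrt{\pi t})$. Therefore
$$
\TV(P_t\eta_s,P_{t+s}\mu)\le\P_g(\tau\le s)+\E_g\Big[1\wedge\frac{V(s)}{\sqrt{\pi t}}\Big].
$$
Take $s=vt$ and apply Lemma \ref{l:drift}.
\end{proof}

The following lemma is a version of Theorem \ref{t:half} in which membership of $D$ is replaced by a lower bound on $u$.

\begin{lemma}\label{l:holes}
Let $\lambda>0$ and $\bar\eta_t=\lambda^{-1}\int_0^\lambda P_t\eta_{vt}\,dv$. Then
$$
\liminf_{t\to0}\int\bar\eta_t\wedge\frac u{\lambda t}\,dx\ \ge\ \frac12 .
$$
\end{lemma}

\begin{proof}
Regard $g$ as a function of the starting point of the path, and define the measures
$$
\pi_{t,s}(U)=\int\gamma_t(y)\int_{\{s<\tau\le\tau^y\}}\1_U(X_{\tau-s}+y)\ g\wedge g^y\,dm\,dy .
$$
Since $g\wedge g^y\le g$, we have $\pi_{t,s}\le P_t\eta_s$. Since $g\wedge g^y\le g^y$ and $m$ is translation invariant,
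$$
\int_0^\infty\pi_{t,s}(U)\,ds\le\int\gamma_t(y)\int\Big(\int_0^{\tau^y}\1_U(X_r+y)\,dr\Big)g^y\,dm\,dy=\int_Uu\,dx .
$$
So the measure $\lambda^{-1}\int_0^\lambda\pi_{t,vt}\,dv$ is dominated both by $\bar\eta_t$ and by $u/(\lambda t)$. By Lemma \ref{l:order} with $f=g$, its total mass is at least $\frac12-o(1)-\P_g(\tau\le\lambda t)$, which tends to $\frac12$.
\end{proof}

\section{Entropy estimates}\label{s:ent}

Let $0<b<1$. Throughout this section $\nu$ is a probability measure, carried by a compact set of regular boundary points of $D$, such that
\begin{equation}\label{e:frost}
\nu(B(x,r))\le c_1r^{d-b},\qquad x\in\R^d,\ r>0 .
\end{equation}
Put $\sigma_t=P_t\nu$ and $a_t=P_tu$. By \eqref{e:frost},
\begin{equation}\label{e:sup}
\sigma_t\le c_2t^{-b/2}.
\end{equation}
Both $\sigma_t$ and $a_t$ are Gaussian convolutions of compactly supported positive measures. Locally uniformly in $t>0$, they have Gaussian decay in $x$, and their logarithms and all derivatives of their logarithms grow at most polynomially. This justifies the differentiations and integrations by parts below.

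Define
$$
S(t)=\int\sigma_t\log\sigma_t\,dx,\qquad I(t)=\int\sigma_t|\nabla\log\sigma_t|^2dx .
$$
Then $S'=-I$, and $S(t)\le\frac b2\log(1/t)+O(1)$ by \eqref{e:sup}.

\begin{lemma}\label{l:smooth}
If $c>0$, $v>0$ and $c+v\le1$, then $\Av\TV(\sigma_{ct},\sigma_{(1+v)t})\le\frac12\sqrt{b\log(1/c)}$.
\end{lemma}

\begin{proof}
For $r,h>0$, Jensen's inequality gives $\log\sigma_{r+2h}\ge P_h\log\sigma_{r+h}$. Hence
$$
\int\sigma_r\log\frac{\sigma_r}{\sigma_{r+2h}}\,dx\le S(r)-S(r+h).
$$
Take $r=ct$ and $r+2h=(1+v)t$, so that $r+h\le t$. Since $S$ is non-increasing, Pinsker's inequality yields
$$
2\TV(\sigma_{ct},\sigma_{(1+v)t})^2\le S(ct)-S(t).
$$
Moreover,
$$
\int_\delta^1\big(S(ct)-S(t)\big)\frac{dt}t=\int_{c\delta}^\delta S(t)\frac{dt}t-\int_c^1S(t)\frac{dt}t
\le\frac b2\log\frac1c\,\log\frac1\delta+O(1).
$$
The claim follows from $\Av\sqrt F\le\sqrt{\Av F}$.
\end{proof}

\begin{lemma}\label{l:thick}
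For every $L>0$,
$$
\Av\int\sigma_t\wedge\frac u{Lt}\,dx\ \le\ b+\frac5L .
$$
\end{lemma}

\begin{proof}
We omit the subscript $t$ where possible. Put $N=a/(t\sigma)$ and
$$
R(t)=\int\frac{\sigma N}{L+N}\,dx,\quad \Psi(t)=\int\sigma\log(L+N)\,dx,\quad J(t)=\int\sigma|\nabla\log(L+N)|^2dx .
$$

\emph{Step 1: a differential inequality.} Since $\sigma$ and $a$ solve the heat equation, for any smooth function $\phi$ on $(0,\infty)$ we have
$$
(\partial_t-\Delta)\big(\sigma\phi(N)\big)=-t^{-1}\sigma N\phi'(N)-\sigma\phi''(N)|\nabla N|^2 .
$$
Taking $\phi(N)=\log(L+N)$ and integrating gives
\begin{equation}\label{e:psi}
R=tJ-t\Psi' .
\end{equation}
By \eqref{e:lap}, $\Delta a\le P_t\mu$. Also $\nabla a=t(\sigma\nabla N+N\nabla\sigma)$. Integration by parts therefore gives
\begin{align*}
\frac1L\ \ge\ \int\frac{\Delta a}{L+N}\,dx
&=\int\frac{\nabla a\cdot\nabla N}{(L+N)^2}\,dx\\
&=tJ+t\int\frac{\sigma N}{L+N}\,\nabla\log\sigma\cdot\nabla\log(L+N)\,dx\ \ge\ tJ-\frac t2(I+J).
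\end{align*}
Thus $tJ\le2/L+tI$. Together with \eqref{e:psi} and $I=-S'$, this shows that
\begin{equation}\label{e:R}
R\le\frac2L-t\,(\Psi+S)' .
\end{equation}

\emph{Step 2: the growth of $\Psi+S$.} At a regular boundary point $z$ the bounded function $u$ is continuous and zero, so $a_s(z)\to0$ as $s\to0$. Since $\partial_sa_s\le P_s\mu$, the symmetry of $P_s$ and \eqref{e:sup} give
$$
\int\sigma_ta_t\,dx=\int a_{2t}\,d\nu\le\int_0^{2t}\!\!\int\sigma_s\,d\mu\,ds\le c_3t^{1-b/2}.
$$
By Jensen's inequality and \eqref{e:sup},
$$
(\Psi+S)(t)=\int\sigma\log\Big(L\sigma+\frac at\Big)dx\le\log\int\sigma\Big(L\sigma+\frac at\Big)dx\le\frac b2\log\frac1t+O(1).
$$
Integrating \eqref{e:R} against $dt/t$ over $(\delta,1)$, we obtain $\Av R\le2/L+b/2$.

\emph{Step 3: from $a_t$ to $u$.} By \eqref{e:lap}, $\partial_sa_s\ge-P_sg$. Hence $u\le a_t+\int_0^tP_sg\,ds$ almost everywhere, and the last term has integral $t$. Since $1\wedge(N/L)\le2N/(L+N)$, we conclude that
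$$
\int\sigma_t\wedge\frac u{Lt}\,dx\le\int\sigma_t\wedge\frac{a_t}{Lt}\,dx+\frac1L\le2R(t)+\frac1L .
$$
The lemma now follows from Step 2.
\end{proof}

\section{The dimension of harmonic measure}\label{s:dim}

\begin{proof}[Proof of Theorem \ref{t:dim}]
Let $D_n$ be the component of $D\cap B(x,n)$ that contains $x$. A path with $\tau<\infty$ leaves $D$ and $D_n$ at the same time for all large $n$. So we may assume that $D$ is bounded and connected.

Let $b=1/20$. The set of $z$ with $\limsup_{r\to0}r^{b-d}\omega^x(B(z,r))=\infty$ is $\sH^{d-b}$-null; see \cite[Theorem 6.9]{Mat}. Suppose that it does not carry $\omega^x$. Then there is a compact set $K$ of regular boundary points with $\omega^x(K)>0$ such that $\omega^x(B(z,r))\le c_4r^{d-b}$ for all $z\in K$ and $r>0$.

By Lemma \ref{l:final}, the harmonic function $y\mapsto\omega^y(K)$ has supremum $1$ in $D$. We can therefore choose $g\in C_c^\infty(D)$ so that $\mu=\omega^g$ satisfies $\mu(K)\ge0.999$. Let $\nu=\mu(\,\cdot\cap K)/\mu(K)$. By Harnack's inequality $\mu\le c_5\omega^x$, so $\nu$ satisfies \eqref{e:frost}. Moreover, $\TV(P_s\mu,\sigma_s)\le\TV(\mu,\nu)\le0.001$ for all $s>0$.

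Take
$$
\lambda=\frac1{500},\qquad L=200,\qquad c=\frac\lambda L=10^{-5}.
$$
Since $\lambda t=L\,ct$, we have
$$
\int\bar\eta_t\wedge\frac u{\lambda t}\,dx\le\TV(\bar\eta_t,\sigma_{ct})+\int\sigma_{ct}\wedge\frac u{L\,ct}\,dx .
$$
By convexity and the triangle inequality,
$$
\TV(\bar\eta_t,\sigma_{ct})\le0.001+\frac1\lambda\int_0^\lambda\Big(\TV(P_t\eta_{vt},P_{(1+v)t}\mu)+\TV(\sigma_{(1+v)t},\sigma_{ct})\Big)dv .
$$
Now apply $\Av$. Lemma \ref{l:holes} bounds the left side of the first inequality from below, and Lemmas \ref{l:free}, \ref{l:smooth} and \ref{l:thick} bound the other terms from above. We get
\begin{align*}
\frac12&\le0.001+\frac43\sqrt{\frac\lambda\pi}+\frac12\sqrt{b\log10^5}+b+\frac5L\\
&<0.001+0.034+0.380+0.050+0.025=0.49 .
\end{align*}
This contradiction proves the theorem.
\end{proof}

We finish by showing that, for stable processes, the singularity in Theorem \ref{t:two}(1) need not come with any loss of dimension.

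\begin{example}\label{ex:stable}
Let $X$ be an isotropic $\alpha$-stable process, $0<\alpha<2$. Let $F_0=[0,1]^d$ and $g=\1_{F_0}$. We construct a compact null set $F\subset F_0$ such that, for $D=\R^d\setminus F$, no set of dimension less than $d$ carries $\omega^g$.

Let $T$ be the entrance time of $\Pi=\{x:x_1\in\bigcup_{j\in\mathbb Z}[2j,2j+1]\}$. The first coordinate of $X$ leaves intervals by jumps, so the distribution of $X_T$ under $m$ has a density $k$, which is periodic and finite a.e. Let $\beta(\Lambda)$ be the probability that $\max\{T^{1/\alpha},|X_T-X_0|,k(X_T)\}>\Lambda$ when $X_0$ is uniform on $[0,2]^d$. Then $\beta(\Lambda)\to0$ as $\Lambda\to\infty$.

Put $M_0=1$. Inductively choose $\Lambda_n\ge1$ with $M_{n-1}\beta(\Lambda_n)\le4^{-n}$, and put $M_n=\Lambda_nM_{n-1}$. Define $F_n=F_{n-1}\cap\varepsilon_n\Pi$, where $1/\varepsilon_n$ is a large even integer. Let $r_n=\Lambda_n\varepsilon_n$, and let $T_n$ be the entrance time of $F_n$.

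Starting from the sure event $G_0$, we obtain decreasing events $G_n\in\sF_{T_n}$ with $\P_g(G_{n-1}\setminus G_n)\le2\cdot4^{-n}$ such that on $G_n$
$$
T_n-T_{n-1}\le r_n^\alpha,\qquad|X_{T_n}-X_{T_{n-1}}|\le r_n,\qquad X_{T_n}\text{ has density at most }M_n .
$$
Indeed, by the strong Markov property, scaling and periodicity, the first entrance into $\varepsilon_n\Pi$ from time $T_{n-1}$ on has these properties outside a part of $G_{n-1}$ of probability at most $M_{n-1}\beta(\Lambda_n)$. This entrance is also the first entrance into $F_n$, unless $X_{T_{n-1}}$ is within $r_n$ of $\partial F_{n-1}$. For small $\varepsilon_n$ that exception has probability at most $4^{-n}$ on $G_{n-1}$. Decreasing $\varepsilon_n$ further, we also arrange that $r_n\le r_{n-1}/2$ for $n\ge2$, that $M_n\le\log(1/r_n)$, and that $|F_n|\le\frac23|F_{n-1}|$.

Let $F=\bigcap_nF_n$ and $G=\bigcap_nG_n$, so that $|F|=0$ and $\P_g(G)\ge1/3$. By quasi-left continuity, $T_n\uparrow\tau<\infty$ and $|X_\tau-X_{T_n}|\le2r_{n+1}$ a.s.\ on $G$. Since $X$ does not jump into a null set, $G\subset\sC$ a.s. Finally, for $r_{n+1}\le r\le r_n$ and every $z$,
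$$
\P_g\big(G,\ X_\tau\in B(z,r)\big)\le M_n|B(z,3r)|\le c_6\,r^d\log(1/r).
$$
So this nonzero part of $\omega^g$ gives no mass to any set of dimension less than $d$.
\end{example}

\end{document}
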